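\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\zb}{{\bar z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Blow-up rates are quantized for harmonic map heat flow]{Blow-up rates are quantized at simple singularities of harmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

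\begin{document}

\begin{abstract}
Suppose the harmonic map heat flow from a planar domain to the round $2$-sphere forms a single bubble of degree one at a finite time $T$. Assuming no symmetry, we show that the bubble shrinks either at one of the rates $(T-t)^k|\log(T-t)|^{-2k/(2k-1)}$ predicted by van den Berg, Hulshof and King, or faster than every power of $T-t$. In particular, the rate with $k=1$ is the slowest possible.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

The harmonic map heat flow from an open set $\Omega\subset\C$ to the unit sphere $S^2\subset\mathbb R^3$ is the equation
\begin{equation}\label{eq:flow}
u_t=\Delta u+|\nabla u|^2u .
\end{equation}
Struwe \cite{Struwe} showed that a solution of bounded energy can only become singular by concentrating harmonic spheres, or \emph{bubbles}, at isolated points. Chang, Ding and Ye \cite{CDY} showed that this can happen at a finite time $T$. A basic problem is to determine how fast the scale $\lambda(t)$ of a bubble tends to zero.

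Using matched asymptotics for corotational maps, van den Berg, Hulshof and King \cite{BHK} predicted a discrete list of rates:
\begin{equation}\label{eq:rates}
\lambda(t)\sim\kappa\,\frac{(T-t)^k}{|\log(T-t)|^{2k/(2k-1)}},\qquad k=1,2,3,\dots
\end{equation}
Rapha\"el and Schweyer \cite{RS1,RS2} constructed corotational solutions with each of these rates. D\'avila, del Pino and Wei \cite{DPW} constructed solutions with $k=1$ on general domains. In all of these examples, each singular point carries one bubble of degree one.

The converse problem is to show that an arbitrary singularity of this kind obeys \eqref{eq:rates}. For corotational flows on the disc, Angenent, Hulshof and Matano \cite{AHM} proved that $\lambda(t)=o(T-t)$. Without symmetry, and for any compact target, Topping \cite{Topping2} improved on the Type I scale $\sqrt{T-t}$ by a logarithmic factor. Song and Waldron \cite{SW} improved on it by a power for almost holomorphic maps. There are recent classification and nonexistence theorems for equivariant maps of degree at least two \cite{KM1,JK,Samuelian}, and nonradial rigidity results for the energy-critical heat equation in high dimensions \cite{KM2}. These do not cover the degree one bubble, whose slowly decaying tail produces the logarithms in \eqref{eq:rates}.

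\subsection{Main result}

We call a singularity \emph{simple} if the energy that concentrates there is $4\pi$, the energy of one bubble of degree $\pm1$: see Definition \ref{dfn:simple}. Let $\sigma:\C\cup\{\infty\}\to S^2$ be the inverse of stereographic projection.

\begin{theorem}\label{thm:main}
Let $u:\Omega\times[0,T)\to S^2$ be a smooth solution of \eqref{eq:flow} with uniformly bounded energy and a simple singularity at $(z_0,T)$, where $z_0\in\Omega$. After composing $u$ with an isometry of $S^2$, there are continuous functions $a(t)\in\C\setminus\{0\}$ and $\xi(t)\to z_0$ such that, for every $\epsilon>0$,
\begin{equation}\label{eq:main.profile}
\Big|u(z,t)-\sigma\Big(\frac{a(t)}{z-\xi(t)}\Big)\Big|\lesssim_\epsilon\big(|z-z_0|+\sqrt{T-t}\,\big)^{1-\epsilon}
\end{equation}
near $(z_0,T)$, and one of the following holds as $t\nearrow T$.
\begin{itemize}
\item[(i)] There are an integer $k\geq1$ and $\kappa\in\C\setminus\{0\}$ such that
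\begin{equation}\label{eq:main.rate}
a(t)=(\kappa+o(1))\,\frac{(T-t)^k}{|\log(T-t)|^{2k/(2k-1)}}.
\end{equation}
\item[(ii)] $a(t)=O((T-t)^n)$ for every $n$.
\end{itemize}
\end{theorem}

\begin{remark}
The scale of the bubble is $\lambda=|a|$. In both cases we deduce that, for every $r>0$,
\begin{equation}\label{eq:universal}
\liminf_{t\nearrow T}\frac{T-t}{|\log(T-t)|^2}\,\sup_{B_r(z_0)}|\nabla u(\cdot,t)|>0 .
\end{equation}
This is sharp by \cite{RS1,DPW}, and every $k$ occurs by \cite{RS2}. In case (i) the argument of $a$ also converges, so the bubble is unique and does not keep rotating.
\end{remark}

\begin{remark}
Every singularity is simple if the energy stays below a constant less than $8\pi$. The same is true for corotational flows, which form no bubble trees \cite{Hout,Kim}. As far as we know, Theorem \ref{thm:main} is new even for these. The theorem is local, and no boundary condition is imposed. We do not know whether case (ii) occurs, and we make no claim about singularities of energy $8\pi$ or more.
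\end{remark}

\begin{remark}
The strategy comes from the work of Lotay and Oliveira \cite{LO} on neck pinches of Lagrangian mean curvature flow, which builds on that of Sz\'ekelyhidi \cite{Szeke}. There the velocity is the derivative of a solution of the heat equation, the Lagrangian angle. They show that once a constant mode of this solution dominates, it decays more slowly than every power, and they then integrate the velocity along a ``bridge'' through the neck. Here $\bar\partial u$ takes the place of the angle. We use the bridge in both directions, and precisely enough to obtain a differential equation for the slow mode.
\end{remark}

\subsection{Organization}

In Section \ref{sec:prelim} we define $a$ and $\xi$ and prove \eqref{eq:main.profile}. Section \ref{sec:bridge} gives the bridge (Lemma \ref{lem:bridge}), which compares the values of $\bar\partial u$ at the two ends of the neck around the bubble. In Section \ref{sec:slow} we expand $u$ at the singular point, one degree at a time, and show that the expansion can only be stopped by a slowly decaying mode (Proposition \ref{prop:slow}). Section \ref{sec:size} shows that such a mode keeps the bubble from being extremely small at most times (Proposition \ref{prop:size}). These results are combined in Section \ref{sec:proof} to compute the rate.

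\section{Preliminaries}\label{sec:prelim}

We move $(z_0,T)$ to $(0,0)$, so that $t<0$, and write
\[
\rho=|t|^{1/2},\qquad \tau=-\log|t|,\qquad d=|z|+\rho .
\]
We use the cylinders $\cC_R=B_R(0)\times[-R^2,0)$ and $\cC_s(z_1,t_1)=B_s(z_1)\times[t_1-s^2,t_1]$, and $\avg$ denotes the mean value over a set. All estimates are asserted for points close enough to $(0,0)$ and for small enough radii. Implicit constants may depend on $u$ and on fixed parameters such as $\epsilon$.

We will often use the following standard consequence of Caccioppoli's inequality and the $\epsilon$-regularity of \cite{Struwe}. If the oscillation $\omega$ of $u$ on $\cC_s(z_1,t_1)$ is less than a universal constant, then
\begin{equation}\label{eq:interior}
s^j|\nabla^ju|\lesssim_j\omega\quad\text{on }\cC_{s/2}(z_1,t_1),\qquad j\geq1.
\end{equation}

\subsection{The antiholomorphic derivative}

Write $u=\sigma(w)$ and set
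\[
q=w_\zb,\qquad \Gamma(w)=-\frac{2\bar w}{1+|w|^2},\qquad \beta=\Gamma(w)w_z,\qquad f=\frac{|w_\zb|}{1+|w|^2},\qquad g=\frac{|w_z|}{1+|w|^2}.
\]
The functions $f^2$ and $g^2$ are smooth across the poles of $w$. The energy density is $e=\frac12|\nabla u|^2=4(g^2+f^2)$ and the Jacobian is $J(u)=4(g^2-f^2)$. Away from the poles, \eqref{eq:flow} and its $\zb$-derivative read
\begin{equation}\label{eq:w}
w_t=\Delta w+N(w),\quad N(w):=4\beta q,\qquad\text{and}\qquad \cL q:=q_t-\Delta q-4\partial_\zb(\beta q)=0 .
\end{equation}

We also regard $q$ as a section of the line bundle $u^*TS^2$, with norm $\|y\|=|y|/(1+|w|^2)$ and unitary connection $D=\mathrm d+\Gamma(w)\,\mathrm dw$. We have $w_t=4D_zq$ and $D_tq=D_\zb w_t$, so $\cD q=0$ for $\cD=D_t-4D_\zb D_z$. Since $[D_\zb,D_z]=-2(g^2-f^2)$, this operator has the two expressions
\begin{equation}\label{eq:D}
\cD y=D_ty-D_1D_1y-D_2D_2y+4(g^2-f^2)y=\cL y+4\Gamma(w)(q_zy-qy_z).
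\end{equation}
In particular,
\begin{equation}\label{eq:Bochner}
(\partial_t-\Delta)f^2=-2\|Dq\|^2-8g^2f^2+8f^4,\qquad |u_t|+|\nabla f|\lesssim\|Dq\| .
\end{equation}
Finally, for any family $u_s$ of maps to $S^2$ and any test function $\zeta$, Stokes' theorem gives
\begin{equation}\label{eq:Jacobian}
\Big|\frac{\mathrm d}{\mathrm ds}\int\zeta J(u_s)\Big|\lesssim\int|\nabla\zeta|\,|\partial_su_s|\,|\nabla u_s| .
\end{equation}

\subsection{Simple singularities}

By \cite{Struwe}, $u$ extends smoothly to $t=0$ on a punctured neighbourhood of the origin. By \cite{Qing}, the limit below is a positive multiple of $4\pi$.

\begin{definition}\label{dfn:simple}
The singularity is \emph{simple} if $\lim_{r\to0}\lim_{t\nearrow0}\int_{B_r}e=4\pi$.
\end{definition}

We assume this from now on. The use of the antiholomorphic energy in this setting goes back to \cite{Topping1}. The next lemma, the continuity of $u(\cdot,0)$ and the bound $\lambda\lesssim|t|$ below are essentially contained in \cite{LY,SW}. We include proofs in the form we need.

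\begin{lemma}\label{lem:bounded}
After possibly composing $u$ with a reflection, $f$ is bounded near $(0,0)$.
\end{lemma}

\begin{proof}
The local energy identity shows that $u_t$ is square integrable near $(0,0)$, and that $\int\zeta^2e$ has a limit as $t\nearrow0$ for each cutoff $\zeta$. By \eqref{eq:Jacobian}, so does $\int\zeta^2J$. Hence $4g^2$ and $4f^2$ concentrate well-defined masses at the origin, whose sum is $4\pi$. There is at least one bubble, and it is holomorphic or antiholomorphic with energy at least $4\pi$. So one of the two masses is zero, and after a reflection it is that of $f^2$. Thus $\int_{B_r}f^2$ is as small as we wish for small $r$ and all $t$ near $0$. Since $(\partial_t-\Delta)f^2\leq8f^4$, the usual $\epsilon$-regularity argument, by point selection and the mean value inequality, bounds $f$.
\end{proof}

We now describe each time slice using the Carleman similarity principle, as in \cite{FHS}.

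\begin{lemma}\label{lem:structure}
After a rotation of $S^2$, there are continuous functions $a\neq0$, $\xi$ and $b$ of $t$, with $|b|\leq\frac1{10}$, such that $\lambda:=|a|$ and $\xi$ tend to $0$ and, for every $\epsilon>0$,
\begin{equation}\label{eq:structure}
\Big|u(z,t)-\sigma\Big(\frac{a}{z-\xi}+b\Big)\Big|\lesssim(|z-\xi|+\lambda)^{1-\epsilon}.
\end{equation}
Moreover, $g\gtrsim1/\lambda$ on at least half of the disc $B_\lambda(\xi)$.
\end{lemma}

\begin{proof}
Since $u(\cdot,0)$ has finite energy, we can fix a small $r_0$ for which the curve $u(\partial B_{r_0},0)$ is as short as we wish. Rotate $S^2$ so that this curve lies in a very small cap about $\sigma(0)$. For $t$ near $0$ the same holds for $u(\partial B_{r_0},t)$, and $\int_{B_{r_0}}J$ is close to $4\pi$. So $u(\cdot,t)|_{B_{r_0}}$ has degree one relative to the cap.

Let matrices act on $\C\cup\{\infty\}$ by M\"obius transformations. The matrix
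\[
A=\frac{q}{(1+|w|^2)^2}\begin{pmatrix}\bar w&1\\-\bar w^2&-\bar w\end{pmatrix}
\]
extends smoothly across the poles and has norm $f$. The vector field it generates takes the value $q$ at the point $w$. As $f$ is bounded and $r_0$ is small, the Cauchy transform and the contraction principle give a solution of $G_\zb=AG$ on $B_{r_0}$ with $|G-I|\lesssim r_0$. It is continuous in $t$, and bounded uniformly in $t$ in every $W^{1,p}$ with $p<\infty$, hence in $C^{1-\epsilon}$.

The function $\Phi=G^{-1}\cdot w$ satisfies $\Phi_\zb=0$, so it is meromorphic. It is small on $\partial B_{r_0}$ and has the same relative degree as $u$. Therefore
\[
\Phi(z)=\frac{a_0}{z-\xi_0}+H(z),\qquad a_0\neq0,
\]
where $H$ is the Cauchy integral of the boundary values of $\Phi$. On $B_{r_0/2}$, $H$ is small and uniformly Lipschitz.

If $|a_0|+|\xi_0|$ stayed away from zero along a sequence $t_i\to0$, the maps $u(\cdot,t_i)$ would be equicontinuous near the origin. By \eqref{eq:Jacobian}, applied to a short homotopy to a constant, $J$ would then not concentrate. Hence $a_0,\xi_0\to0$. Define $a,\xi,b$ by
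\[
\frac a{z-\xi}+b=G(\xi_0)\cdot\Big(\frac{a_0}{z-\xi_0}+H(\xi_0)\Big).
\]
Then $b$ is small, $|a|$ is comparable to $|a_0|$, and $|\xi-\xi_0|\lesssim|a_0|$. The regularity of $G$ and $H$ gives \eqref{eq:structure}. On $B_\lambda(\xi)$ we have $|\nabla u|+|\nabla G|\gtrsim|\nabla(\sigma\circ\Phi)|\gtrsim1/\lambda$. The last claim follows, because $\int_{B_\lambda(\xi)}|\nabla G|^2\to0$ and $f$ is bounded.
\end{proof}

\subsection{Motion of the bubble}

The bubble moves at a speed controlled by $f$.

\begin{lemma}\label{lem:motion}
The following estimates hold.
\begin{itemize}
\item[(a)] $|\xi(t')-\xi(t)|+\lambda(t')\lesssim\lambda(t)+|t-t'|$.
\item[(b)] If $f\lesssim M+|z|$ on $\cC_\rho$, where $\rho=|t|^{1/2}$, then $\lambda(t)+|\xi(t)|\lesssim M|t|$.
\item[(c)] $|b(t')-b(t)|\lesssim(\lambda(t)+|t-t'|^{1/2})^{1-\epsilon}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $f\leq M$ on $B_{3h}(z_1)\times[t_0,t_1]$. By Lemma \ref{lem:bounded} we may assume $M\lesssim1$. Integrating \eqref{eq:Bochner} against a cutoff gives $\int_{t_0}^{t_1}\int_{B_{2h}(z_1)}|u_t|^2\lesssim M^2(t_1-t_0+h^2)$, so
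\begin{equation}\label{eq:speed}
\int_{t_0}^{t_1}\|u_t\|_{L^2(B_{2h}(z_1))}\,\mathrm dt\lesssim M(t_1-t_0+h^2).
\end{equation}
Let $\zeta$ be a standard cutoff between $B_h(z_1)$ and $B_{2h}(z_1)$. By \eqref{eq:Jacobian} and \eqref{eq:speed}, $\int\zeta J(u)$ varies on $[t_0,t_1]$ by $O(M(t_1-t_0)/h+h)$. By \eqref{eq:Jacobian} and \eqref{eq:structure}, it is also close to the same integral for the M\"obius map in \eqref{eq:structure}. The latter is close to $4\pi$ if $(|\xi-z_1|+\lambda)/h$ is small, and close to $0$ if this ratio is large.

Hence there is $\delta>0$ with the following property. If $M(t_1-t_0)\leq\delta h$, and $|\xi-z_1|+\lambda\leq\delta h$ at one time in $[t_0,t_1]$, then $|\xi-z_1|+\lambda\lesssim h$ on all of $[t_0,t_1]$. For (a), take $z_1=\xi(t)$ and let $h$ be a large multiple of $\lambda(t)+|t-t'|$. For (b), take $z_1=0$ and $t_0=t$, let $h$ be a large multiple of $M|t|$, and let $t_1\to0$.

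For (c), let $r$ be a large multiple of $\lambda(t)+|t-t'|^{1/2}$. By (a) and \eqref{eq:structure}, between the times $t$ and $t'$ the mean of $w$ over $B_{2r}(\xi(t))\setminus B_r(\xi(t))$ equals $b+O(r^{1-\epsilon})$. By \eqref{eq:speed}, this mean varies by $O(r)$.
\end{proof}

By (c), $b$ has a limit $b(0)$, and \eqref{eq:structure} shows that $u(z,0)\to\sigma(b(0))$ as $z\to0$. We may therefore choose the rotation in Lemma \ref{lem:structure} so that $b(0)=0$. Then $|b|\lesssim\rho^{1-\epsilon}$ and $\lambda+|\xi|\lesssim\rho^2$. This proves \eqref{eq:main.profile}, and it gives
\begin{equation}\label{eq:tail}
w=\frac a{z-\xi}+O(d^{1-\epsilon})\qquad\text{for }|z-\xi|\geq\lambda .
\end{equation}

\section{Logarithmic bridge}\label{sec:bridge}

In \cite{LO} the velocity is integrated along one curve through the neck. We integrate along all the rays of an annulus at once, which keeps track of its conformal length. Given a centre $z_1$, let $\mean y_r$ be the mean of $y$ on $\partial B_r(z_1)$, and define the residue
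\[
A_y(r,t)=\frac1{2\pi i}\oint_{\partial B_r(z_1)}y\,\mathrm dz=\mean{(z-z_1)y}_r .
\]

\begin{lemma}\label{lem:bridge}
Let $r_0<r_1$ and $t_0<t_1<0$.
\begin{itemize}
\item[(a)] If $y_t-\Delta y=F$ on $\{r_0\leq|z-z_1|\leq r_1\}\times[t_0,t_1]$, then $\partial_rA_y=2r\mean{y_\zb}_r$ and
\[
\int_{t_0}^{t_1}\big(\mean{y_\zb}_{r_1}-\mean{y_\zb}_{r_0}\big)\mathrm dt=\frac12\int_{r_0}^{r_1}\big(A_y(r,t_1)-A_y(r,t_0)\big)\frac{\mathrm dr}r+O\Big(\int_{t_0}^{t_1}\!\!\int_{r_0}^{r_1}\mean{|F|}_r\,\mathrm dr\,\mathrm dt\Big).
\]
\item[(b)] There are constants $\delta_0,C>0$ such that, if $|\xi-z_1|+\lambda\leq r_0/4$ on $[t_0,t_1]$ and $f\leq M$ on $B_{r_1}(z_1)\times[t_0,t_1]$, then
\[
\int_{t_0}^{t_1}\Big(1+\delta_0\frac{\log(r_1/r_0)}{\log(r_0/\lambda)}\Big)\mean{f^2}_{r_0}\,\mathrm dt\leq\int_{t_0}^{t_1}\mean{f^2}_{r_1}\,\mathrm dt+Cr_1^2M^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The formula for $\partial_rA_y$ is Stokes' theorem. Since $(z-z_1)\partial_z=\frac12(r\partial_r-i\partial_\theta)$ and $\Delta y=4\partial_zy_\zb$, we have $\partial_tA_y=2r\partial_r\mean{y_\zb}_r+\mean{(z-z_1)F}_r$. Divide by $2r$ and integrate.

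(b) Let $\chi=\log(r_1/\max\{|z-z_1|,r_0\})$ on $B_{r_1}(z_1)$. Then $\int\chi\lesssim r_1^2$ and $\int\chi\Delta f^2=2\pi(\mean{f^2}_{r_1}-\mean{f^2}_{r_0})$. Integrating \eqref{eq:Bochner} against $\chi$ gives
\[
\log\frac{r_1}{r_0}\int_{t_0}^{t_1}I\,\mathrm dt\lesssim\int_{t_0}^{t_1}\big(\mean{f^2}_{r_1}-\mean{f^2}_{r_0}\big)\mathrm dt+Cr_1^2M^2,\qquad I:=\int_{B_{r_0}(z_1)}\big(|\nabla f|^2+g^2f^2\big).
\]
It remains to show that $\mean{f^2}_{r_0}\lesssim I\log(r_0/\lambda)$. By the last claim of Lemma \ref{lem:structure} and the Poincar\'e and trace inequalities, the mean of $f$ on $\partial B_\lambda(\xi)$ is $O(I^{1/2})$. Integrating $\nabla f$ along the rays from $\xi$ and using Cauchy--Schwarz, its mean on $\partial B_{r_0/2}(\xi)$ is $O((I\log(r_0/\lambda))^{1/2})$. The Poincar\'e and trace inequalities on $B_{r_0}(z_1)$ finish the proof.
\end{proof}

\section{Slow decay estimate}\label{sec:slow}

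Without symmetry, the mode that drives the bubble may be hidden beneath much larger terms, which we have to remove first. Give $z,\zb$ degree one and $t$ degree two. A polynomial $P(z,\zb,t)$ is \emph{admissible} if $P(0,0)=0$ and $P_\zb(0,t)\equiv0$. In that case $|P|\lesssim d$ and $|P_\zb|\lesssim|z|$. We write $\cR(P)=P_t-\Delta P-N(P)$, which is a smooth function.

\begin{definition}\label{dfn:order}
Let $m\geq1$ be an integer. The singularity has \emph{order at least $m$} if there is an admissible $P$ with $\cR(P)=O(d^{m-2})$ such that, for every small $\epsilon>0$,
\begin{equation}\label{eq:order}
\lambda+|\xi|\lesssim\rho^{m+1-\epsilon},\qquad\text{and}\qquad|w-P|\lesssim\frac{d^{m+1-\epsilon}}{|z|}\quad\text{for }|z|\geq\rho^{m+1-\epsilon}.
\end{equation}
\end{definition}

By \eqref{eq:tail} the order is at least one, with $P=0$. For the rest of this section, suppose that it is at least $m$.

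Adding an admissible homogeneous polynomial $P_m$ of degree $m$ to $P$ preserves \eqref{eq:order}, and changes $\cR(P)$ by $(\partial_t-\Delta)P_m+O(d^m)$. Let $Y$ be the part of $\cR(P)$ of degree $m-2$, and put $\Delta^{-1}(z^j\zb^l)=z^{j+1}\zb^{l+1}/(4(j+1)(l+1))$. Then $P_m=\sum_{i\geq0}\Delta^{-i-1}\partial_t^iY$ is divisible by $|z|^2$, hence admissible, and $(\partial_t-\Delta)P_m=-Y$. So we may assume that
\begin{equation}\label{eq:residual}
\cR(P)=O(d^{m-1}).
\end{equation}

Fix $\epsilon\in(0,\frac1{10})$ and put $h(t)=\rho^{m+1-\epsilon}$. Let $\eta$ be a fixed smooth function of $|z|/h$ which is $0$ for $|z|\leq h$ and $1$ for $|z|\geq2h$. Define
\[
\Pi=P_\zb,\qquad v=\eta(w-P),\qquad \psi=\frac{q-\eta\Pi}{1+|w|^2},\qquad M(R)=\sup_{\cC_R}|\psi| ,
\]
with $\psi=f$ at the poles of $w$. Thus $|\psi|=f$ for $|z|\leq h$, and $f\lesssim|\psi|+|z|$ everywhere.

Let $K$ be the heat kernel, extended by zero to negative times. For $t'<0$, consider the term of degree $m$ in the Taylor expansion of $-4\pi K_z(z,t-t')$ at $(z,t)=(0,0)$. It vanishes if $m$ is even, because $K_z$ is odd in $z$. If $m=2k-1$, then by scaling it has the form
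\begin{equation}\label{eq:Z}
\tfrac k4|t'|^{-k-1}Z(z,t),
\end{equation}
where $Z$ is a fixed homogeneous caloric polynomial and $Z_\zb$ is radial. Since $-4\pi K_{z\zb}(0,t-t')=\frac14(t-t')^{-2}$, we have $Z_\zb(0,t)=|t|^{k-1}$.

The aim of this section is the following dichotomy.

\begin{proposition}\label{prop:slow}
Either the singularity has order at least $m+1$, or $m=2k-1$ is odd and the following holds for some choice of $\epsilon$ and $P$ as above. There is a function $c(t)$, nonzero for $t$ near $0$, such that
\begin{gather}
\frac{\mathrm dc}{\mathrm d\tau}=\frac k4\,\frac a{|t|^k},\qquad\Big|\frac{\mathrm dc}{\mathrm d\tau}\Big|\lesssim\frac{|c|}\tau,\label{eq:slow1}\\
M(\rho)\lesssim|c|\rho^{m-1},\qquad\avg_{\cC_\rho}|v-c(t)Z|\lesssim\frac{|c|\rho^m}\tau .\label{eq:slow2}
\end{gather}
\end{proposition}

We start with pointwise bounds in the region $|z|\geq h$. Put $X=d^{m+1-\epsilon}/|z|$ there, so that $X\lesssim\min\{1,R^{m+1-\epsilon}/|z|\}$ on $\cC_R$. By \eqref{eq:order} with $\epsilon/2$ in place of $\epsilon$, the estimate \eqref{eq:interior} applies on cylinders of radius comparable to $|z|$. On these cylinders $w-P$ solves a linear parabolic system, whose coefficients are smoothly bounded at the scale $|z|$, with inhomogeneous term $-\cR(P)$. Writing $\beta_P=\Gamma(P)P_z$, interior estimates give, for $j\leq2$ and $l\leq1$,
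\begin{equation}\label{eq:derivatives}
|\nabla^j(w-P)|\lesssim\frac X{|z|^j},\qquad|\nabla^l(\beta-\beta_P)|\lesssim\frac X{|z|^{l+1}},\qquad|\beta|\lesssim(X+d)\Big(\frac X{|z|}+1\Big).
\end{equation}
Consequently $F:=(\partial_t-\Delta)(w-P)=4\beta(q-\Pi)+4(\beta-\beta_P)\Pi-\cR(P)$ satisfies
\begin{equation}\label{eq:F}
|F|\lesssim|\beta|\,|q-\Pi|+X+d^{m-1}\qquad\text{for }|z|\geq h.
\end{equation}

Next we control $\psi$ all the way across the bubble. For $s\leq R$ put $\mathrm{err}_R(s)=R^m(s/R)^{1/(2m)}$.

\begin{lemma}\label{lem:meanvalue}
Let $\cC_s(z_1,t_1)\subset\cC_R$ and $Q\in\C$. Then $\int_{B_s(z_1)}|\cL(\eta\Pi)|\lesssim\mathrm{err}_R(s)$ at each time, and
\begin{equation}\label{eq:meanvalue}
\sup_{\cC_{s/2}(z_1,t_1)}|\psi|\leq|Q|+C\Big(\avg_{\cC_s(z_1,t_1)}|\psi-Q|+s^2|Q|+\mathrm{err}_R(s)\Big).
\end{equation}
Moreover, for each $\theta>0$ and all small $R$,
\begin{equation}\label{eq:nonconc}
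M(R)\leq\theta M(4R)+C_\theta\Big(R^{-1}\avg_{\cC_{4R}}|v|+R^m\Big),\qquad\text{and}\qquad M(R)\lesssim R^{m-1-\epsilon}.
\end{equation}
\end{lemma}

\begin{proof}
For $|z|\geq h$ we have
\[
\cL\Pi=\partial_\zb\cR(P)-4\partial_\zb\big((\beta-\beta_P)\Pi\big)=O(d^{m-2}+X/|z|),\qquad q_z\Pi-q\Pi_z=O(X/|z|),
\]
by \eqref{eq:derivatives} and $|\Pi|\lesssim|z|$. The terms involving derivatives of $\eta$ are $O(1/h)$, and they are supported where $X$ is comparable to $1$. So by \eqref{eq:D}, on $\cC_R$,
\[
|\cL(\eta\Pi)|+|\cD(\eta\Pi)|\lesssim S:=R^{m-2}+\min\{|z|^{-1},R^{m+1-\epsilon}|z|^{-2}\}.
\]
The function $S$ is radially decreasing. Hence its integral over $B_s(z_1)$, and the supremum of its Dirichlet potential on that disc, are at most a constant times
\[
\int_{B_s(0)}S\log\frac{2s}{|z|}\lesssim R^{m-2}s^2+\min\{s,R^{m+1/2}\}\lesssim\mathrm{err}_R(s).
\]
Since $\cD q=0$ and $f$ is bounded, \eqref{eq:D} and Kato's inequality give $(\partial_t-\Delta)|\psi|\leq C|\psi|+CS$ weakly. Subtract from $|\psi|-|Q|$ the Dirichlet potential of $C(S+|Q|)$ and apply the mean value inequality for subsolutions. This proves \eqref{eq:meanvalue}.

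Taking $Q=0$ and letting $t_1\to0$, we get $M(R)\lesssim\avg_{\cC_{2R}}|\psi|+R^m$. The set $|z|\leq\theta'R$ contributes $O(\theta'^2M(2R))$ to this average. On the rest of $\cC_{2R}$, the interior estimate for the linear system satisfied by $w-P$ gives $|\psi|\leq|\nabla(w-P)|\lesssim_{\theta'}R^{-1}\avg_{\cC_{4R}}|v|+R^m$. This is the first part of \eqref{eq:nonconc}. By \eqref{eq:order}, $\avg_{\cC_R}|v|\lesssim R^{m-\epsilon}$, and the second part follows by iterating the first with $\theta=4^{-m}$.
\end{proof}

At the Type I scale, the bubble acts on $v$ as a dipole of strength $a$. We exploit this by subtracting Taylor polynomials from the heat kernel, a classical device \cite{Bers}. Fix a small $R_0$ and let $\alpha(\rho)=a(-\rho^2)/\rho^{m+1}$, so that $|\alpha|\lesssim\rho^{-\epsilon}$.

\begin{lemma}\label{lem:expansion}
After adding to $P$ an admissible homogeneous caloric polynomial of degree $m$, we have
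\begin{equation}\label{eq:expansion}
R^{-m}\avg_{\cC_R}|v-c(-R^2)Z|\lesssim\int_0^{R_0}\min\Big\{\frac\rho R,\frac R\rho\Big\}|\alpha(\rho)|\frac{\mathrm d\rho}\rho+R^{1-2\epsilon}.
\end{equation}
Here $c=0$ and $Z=0$ if $m$ is even, while $c$ satisfies the first equation in \eqref{eq:slow1} if $m=2k-1$.
\end{lemma}

\begin{proof}
Using $\Delta=4\partial_z\partial_\zb$, we find $v_t-\Delta v=\partial_zF_1+F_0$, where
\[
F_1=-4\eta_\zb(w-P),\qquad F_0=\eta_t(w-P)-4\eta_z(q-\Pi)+\eta F .
\]
On $\cC_R\cap\{|z|\geq h\}$ we have $|q-\Pi|\lesssim R^{m-1-\epsilon}$ by \eqref{eq:nonconc}, and $\int_{B_R\setminus B_h}|\beta|\lesssim R^{2-\epsilon}$ by \eqref{eq:derivatives}. Also $|\eta_t|\lesssim\rho^{-2}$. With \eqref{eq:F}, this gives
\begin{equation}\label{eq:F0}
\int_{B_R}|F_0|\lesssim R^{m+1-2\epsilon}\qquad\text{for }|t|\leq R^2 .
\end{equation}
On the support of $F_1$, \eqref{eq:tail} gives $w-P=a/(z-\xi)+O(\rho^{1-\epsilon})$. Therefore
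\begin{equation}\label{eq:F1}
\int F_1=-4\pi a+O(\rho^{m+2-2\epsilon}),\qquad\int|F_1|\lesssim|a|+\rho^{m+2-2\epsilon},\qquad\int|z||F_1|\lesssim\rho^{m+3-2\epsilon}.
\end{equation}

On $\cC_{R_0}$ we can write $v=v_0+K*F_0+K_z*F_1$, with the sources restricted to $\cC_{R_0}$. The function $v_0$ is caloric and integrable, so it is smooth up to $(0,0)$. For a source point $(z',t')$ with $d'=|z'|+|t'|^{1/2}$, let $T_l$ be the Taylor polynomial of degree $l$ of $K(z-z',t-t')$ at $(0,0)$. Its homogeneous parts are caloric, and
\[
\avg_{\cC_R}|K(\cdot-z',\cdot-t')-T_l|\lesssim\frac{R^l}{d'^{\,l+2}}\min\Big\{1,\frac R{d'}\Big\}.
\]
The same holds for $K_z$, with one more factor of $1/d'$.

Use $l=m$ for $F_0$. For $F_1$, use $l=m$ when $|t'|\geq R^2$ and $l=m-1$ when $|t'|<R^2$. Summing over dyadic values of $d'$ with \eqref{eq:F0} and \eqref{eq:F1}, the remainders are bounded by $R^m$ times the right-hand side of \eqref{eq:expansion}.

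The only Taylor term that depends on $R$ is the term of degree $m$ coming from $F_1$. By \eqref{eq:F1} we may replace $F_1$ in this term by $-4\pi a\delta_0$. The difference is a fixed homogeneous caloric polynomial, up to an error $O(R^{m+1-2\epsilon})$ on $\cC_R$. By \eqref{eq:Z}, the dipole contributes $\frac k4Z\int_{-R_0^2}^{-R^2}a|t'|^{-k-1}\mathrm dt'$ if $m=2k-1$, and nothing if $m$ is even.

The terms of degree less than $m$ must add up to zero, because $\avg_{\cC_R}|v|\lesssim R^{m-\epsilon}$ and $|\alpha|\lesssim\rho^{-\epsilon}$. The fixed terms of degree $m$ add up to $P_m+c_0Z$, with $P_m$ caloric and admissible. Include $c_0$ in $c$ and replace $P$ by $P+P_m$. This preserves \eqref{eq:order} and \eqref{eq:residual}. It changes $v$ by $-\eta P_m$, which differs from $-P_m$ by $O(R^{m+1})$ in the mean on $\cC_R$.
\end{proof}

A first use of the bridge shows that the dipole is logarithmically weaker than $\psi$.

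\begin{lemma}\label{lem:weak}
We have $|a(t)-a(t/2)|\lesssim\rho^2M(\rho)/\tau+\rho^{m+2-2\epsilon}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:bridge}(a) to $y=w-P$ on $[t,t/2]$, with $z_1=0$, $r_0=2h(t)$ and $r_1=\rho$. On this annulus $|y_\zb|\lesssim M(\rho)$. By \eqref{eq:tail} at $r=r_0$ and the formula for $\partial_rA_y$,
\[
A_y(r,t')=a(t')+O(\rho^{m+2-2\epsilon}+r^2M(\rho)).
\]
By \eqref{eq:derivatives} and \eqref{eq:F}, $\int_{r_0}^{r_1}\mean{|F|}_r\,\mathrm dr\lesssim M(\rho)+\rho^m$. The claim follows, since $\log(r_1/r_0)$ is comparable to $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slow}]
Regard $c$ as a function of $\rho$, and let $\mu(\rho)=M(\rho)/\rho^{m-1}$ and $\gamma=1-3\epsilon$. For a function $y$ on $(0,R_0]$, put
\[
y^*(R)=\sup_{\rho\leq R_0}\min\Big\{\frac\rho R,\frac R\rho\Big\}^\gamma|y(\rho)| .
\]
Then $(y^*)^*=y^*$. Both $\mu^*$ and $c^*$ are finite, since $\mu$ and $c$ are $O(\rho^{-\epsilon})$.

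Summing Lemma \ref{lem:weak} over the times $2^{-i}t$ gives $|\alpha|\lesssim\mu^*/\tau+\rho^\gamma$. As $\gamma<1$, the right-hand side of \eqref{eq:expansion} is $O(\mu^*/\tau+\rho^\gamma)$ as well. So \eqref{eq:nonconc}, with $\theta$ small, gives
\[
\mu\leq\tfrac14\mu^*+C(c^*+\mu^*/\tau+\rho^\gamma)\leq\tfrac12\mu^*+C(c^*+\rho^\gamma)
\]
for all sufficiently small $\rho$. The remaining values of $\rho$ contribute $O(R^\gamma)$ to $\mu^*(R)$. Applying $*$ to both sides, we conclude that
\begin{equation}\label{eq:closed}
\mu^*\lesssim c^*+\rho^\gamma,\qquad\Big|\frac{\mathrm dc}{\mathrm d\tau}\Big|\lesssim|\alpha|\lesssim\frac{c^*}\tau+\rho^\gamma .
\end{equation}

We claim that $c^*(R)\leq|c(R)|+CR^\gamma$. The supremum defining $c^*(R)$ is attained at some $\rho_1$. The claim is clear unless $\rho_1$ is small, $\rho_1\neq R$ and $c(\rho_1)\neq0$. In that case $c^*(\rho_1)=|c(\rho_1)|$, and $\rho_1$ is a critical point of $\rho^{\gamma}|c|$ or of $\rho^{-\gamma}|c|$. Thus $|\mathrm dc/\mathrm d\tau|\geq\frac\gamma2|c|$ at $\rho_1$, and \eqref{eq:closed} forces $|c(\rho_1)|\lesssim\rho_1^\gamma$. Hence $c^*(R)\lesssim R^\gamma$, proving the claim. In particular,
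\[
|\mathrm dc/\mathrm d\tau|\lesssim|c|/\tau+\rho^{1-3\epsilon}.
\]

It follows that $|c|\rho^{4\epsilon-1}$ is increasing in $\tau$ whenever it is at least $1$ and $\tau$ is large. So either $|c|\geq\rho^{1-4\epsilon}$ for all small $\rho$, or $|c|<\rho^{1-4\epsilon}$ for all small $\rho$. In the first case $\rho^\gamma\lesssim|c|/\tau$, and \eqref{eq:closed} and \eqref{eq:expansion} give \eqref{eq:slow1} and \eqref{eq:slow2}.

Suppose instead that the second case holds for every $\epsilon$, as it does when $m$ is even. Then
\[
M(R)\lesssim R^{m-4\epsilon},\qquad\avg_{\cC_R}|v|\lesssim R^{m+1-4\epsilon},\qquad\lambda+|\xi|\lesssim\rho^{m+2-4\epsilon},
\]
where the last bound uses Lemma \ref{lem:motion}(b). Interior estimates give $|w-P|\lesssim d^{m+1-4\epsilon}$ for $|z|\geq\rho/2$. This also shows that the polynomial added in Lemma \ref{lem:expansion} does not depend on $\epsilon$.

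For $r:=\rho^{m+2-5\epsilon}\leq|z|\leq\rho/2$, apply the Cauchy--Pompeiu formula to $w-P$ on $B_\rho\setminus B_{r/2}$. There $w$ is bounded and $|q-\Pi|\lesssim M(\rho)+h$, so
\[
|w-P|\lesssim\frac r{|z|}+\rho^{m+1-4\epsilon}+\rho(M(\rho)+h)\lesssim\frac r{|z|}.
\]
Together with \eqref{eq:residual}, this shows that the order is at least $m+1$.
\end{proof}

\section{Bubble size estimate}\label{sec:size}

We now assume the second alternative of Proposition \ref{prop:slow}, and put $Q(t)=c(t)|t|^{k-1}$. By \eqref{eq:slow1}, $\tau^{-C}\lesssim|c|\lesssim\tau^C$, so any positive power of $\rho$ is negligible compared with $|c|$.

Lemma \ref{lem:bridge}(b) is only useful when $\lambda$ is not too small. This section provides the lower bound that we need.

\begin{proposition}\label{prop:size}
The set of $t'\in[t,t/2]$ with $\lambda(t')\leq\rho^{20m}$ has measure $O(\tau^{-1/2}|t|)$, where $\rho=|t|^{1/2}$.
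\end{proposition}

We first show that $\psi$ is almost constant slightly below the Type I scale.

\begin{lemma}\label{lem:top}
Let $s_0=\tau^{-1/12}\rho$. At time $t$ we have
\begin{align}
q-\Pi&=Q(t)(1+O(\tau^{-1/6}))&&\text{for }\tau^{-1/6}\rho\leq|z|\leq2s_0,\label{eq:top1}\\
f&\leq|Q(t)|(1+C\tau^{-1/6})&&\text{for }|z|\leq h.\label{eq:top2}
\end{align}
Moreover, $\avg_{\cC_{s_0}(\xi(t),t)}|\psi-Q(t)|\lesssim\tau^{-1/6}|Q(t)|$.
\end{lemma}

\begin{proof}
Freeze $c=c(t)$ and let $y=w-P-cZ$. On $\cC_{2\rho}\cap\{|z|\geq\frac12\tau^{-1/6}\rho\}$, we have $|y_t-\Delta y|\lesssim\rho^{m-1}$ by \eqref{eq:derivatives}, \eqref{eq:F} and \eqref{eq:nonconc}. Apply the interior gradient estimate on cylinders of radius $\frac12\tau^{-1/6}\rho$. With \eqref{eq:slow2}, it gives $|\nabla y|\lesssim\tau^{5/6}|Q|/\tau$. Since $Z_\zb=|t|^{k-1}(1+O(|z|^2/\rho^2))$, we obtain \eqref{eq:top1}.

In that region $|w|^2\lesssim\rho$, and $Q$ changes by a factor $1+O(\tau^{-1/6})$ over a time $s_0^2$. The rest of $\cC_{s_0}(\xi(t),t)$ has relative measure $O(\tau^{-1/6})$, and there $|\psi|\lesssim|Q|$. This proves the bound on the average, and \eqref{eq:top2} follows from \eqref{eq:meanvalue}.
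\end{proof}

If the bubble is very small at one time, this constant mode persists down to very small scales around it. The next lemma is the counterpart of the iterated slow decay estimate in \cite[Section 4]{LO}.

\begin{lemma}\label{lem:persist}
Let $z_1=\xi(t_1)$ and $\rho=|t_1|^{1/2}$. Suppose that $\lambda(t_1)^{1/2}\leq s\leq\rho^{4m}$, and put $\ell=|\log s|$. Then there is $Q_s\in\C$ with $|Q_s|\gtrsim s^{1/2}$ such that
\[
\avg_{\cC_s(z_1,t_1)}|\psi-Q_s|\lesssim\frac{|Q_s|}\ell,\qquad\sup_{\cC_{s/2}(z_1,t_1)}f\leq|Q_s|\Big(1+\frac C\ell\Big).
\]
\end{lemma}

\begin{proof}
In this proof all cylinders are centred at $(z_1,t_1)$, and $r=|z-z_1|$. For any $s\in[\lambda(t_1)^{1/2},s_0]$, let $\ell=|\log s|$ and
\[
Q_s=\avg_{\cC_s}\psi,\qquad E(s)=\avg_{\cC_s}|\psi-Q_s|,\qquad M_s=\sup_{\cC_{s/2}}|\psi|,\qquad\mathrm{err}=\mathrm{err}_{2\rho}.
\]
By Lemma \ref{lem:motion}(a), $|\xi-z_1|+\lambda\lesssim s^2$ on $[t_1-4s^2,t_1]$. By Lemma \ref{lem:motion}(c), \eqref{eq:structure} and \eqref{eq:interior}, it follows that
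\begin{equation}\label{eq:local}
|w-b(t_1)|+r|\beta|\lesssim s^{1/2}\qquad\text{on }\cC_s\cap\{r\geq s^{3/2}\}.
\end{equation}

Let $\chi$ be a fixed smooth function of $\log r/\log s$ which is $0$ for $r\leq s^{3/2}$ and $1$ for $r\geq s$. Then $|\nabla\chi|\lesssim1/(r\ell)$, $\int|\Delta\chi|\lesssim1/\ell$ and $\avg_{B_s}|1-\chi|\lesssim1/\ell$. For $\tilde q=q-\eta\Pi$, equation \eqref{eq:w} gives
\[
(\partial_t-\Delta)(\chi\tilde q)=\big[4\partial_\zb(\chi\beta\tilde q)-2\operatorname{div}(\tilde q\nabla\chi)\big]+\big[\tilde q\Delta\chi-4\chi_\zb\beta\tilde q-\chi\cL(\eta\Pi)\big].
\]
At each time, on $B_{s/2}(z_1)$, the first bracket is the divergence of a field of $L^1$ norm $O(sM_s/\ell)$. The second has $L^1$ norm $O(M_s/\ell+\mathrm{err}(s))$, by \eqref{eq:local} and Lemma \ref{lem:meanvalue}. Subtract their heat potentials from $\chi\tilde q$ and divide by $1+|b(t_1)|^2$. We obtain a caloric function $H$ on $\cC_{s/2}$ with
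\[
\avg_{\cC_{s/2}}|\psi-H|\lesssim M_s/\ell+\mathrm{err}(s).
\]
Also $M_s\lesssim|Q_s|+E(s)+\mathrm{err}(s)$ by \eqref{eq:meanvalue}. The interior estimate for $H-Q_s$ now gives, for a fixed small $\vartheta$,
\begin{equation}\label{eq:iteration}
E(\vartheta s)\leq\tfrac14E(s)+C\big(|Q_s|/\ell+\mathrm{err}(s)\big),\qquad|Q_{\vartheta s}-Q_s|\leq\vartheta^{-4}E(s).
\end{equation}

Fix $\delta>0$ such that $1-\vartheta^{-4}\delta\geq\max\{\frac12,\vartheta^{1/(4m)}\}$. We claim that, along the radii $s=\vartheta^is_0$,
\[
E(s)\leq\delta|Q_s|,\qquad|Q_s|\geq\tfrac12|Q(t_1)|(s/s_0)^{1/(4m)}.
\]
For $i=0$ this follows from Lemma \ref{lem:top}. If it holds at $s$, then $\mathrm{err}(s)/|Q_s|\lesssim s^{1/(4m)}\lesssim1/\ell$. So \eqref{eq:iteration} gives $|Q_{\vartheta s}|\geq\vartheta^{1/(4m)}|Q_s|$ and
\[
\frac{E(\vartheta s)}{|Q_{\vartheta s}|}\leq\frac12\,\frac{E(s)}{|Q_s|}+\frac C\ell ,
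\]
which proves the claim by induction.

When $s\leq\rho^{4m}$ the number of steps is comparable to $\ell$, so the last inequality gives $E(s)\lesssim|Q_s|/\ell$. In this range $|Q_s|\gtrsim\rho^ms^{1/4}\geq s^{1/2}$, and $\cC_s\subset\{|z|\leq h\}$, where $|\psi|=f$. The bound on $f$ follows from \eqref{eq:meanvalue}. For a general $s$, take the value $Q_{s'}$ at the next larger radius $s'$ of the sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:size}]
For $s\leq\rho^{5m}$, let $\ell=|\log s|$ and $\cE_s=\{t'\in[t,t/2]:s^8\leq\lambda(t')\leq s^4\}$. Take $t_0<t_1$ in $\cE_s$ with $t_1-t_0\leq s^2/4$, and apply Lemma \ref{lem:persist} at $z_1=\xi(t_1)$. Put $r_0=s^{3/2}$. By Fubini's theorem, there is $r_1\in[\ell^{-1/4}s,2\ell^{-1/4}s]$ such that
\[
\int_{t_0}^{t_1}\mean{|\psi-Q_s|}_{r_1}\,\mathrm dt\lesssim s^2|Q_s|\ell^{-1/2}.
\]

We apply Lemma \ref{lem:bridge}(a) to $y=w$. At the times $t_0$ and $t_1$, Stokes' theorem between $\partial B_\lambda(\xi)$ and $\partial B_r(z_1)$ gives $|A_w|\lesssim s^4+r^2|Q_s|$. By \eqref{eq:local}, $|N(w)|\lesssim s^{1/2}|Q_s|/r$, and $q/\psi$ is constant up to a factor $1+O(s^{1/2})$. As $|Q_s|\gtrsim s^{1/2}$, we obtain
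\[
\int_{t_0}^{t_1}\mean\psi_{r_0}\,\mathrm dt=Q_s(t_1-t_0)+O(s^2|Q_s|\ell^{-1/2}).
\]
Let $M=|Q_s|(1+C/\ell)$ be the upper bound for $f$ from Lemma \ref{lem:persist}. Since $f^2\geq2\operatorname{Re}(\bar Q_s\psi)-|Q_s|^2$, the nonnegative function $M^2-\mean{f^2}_{r_0}$ satisfies
\begin{equation}\label{eq:deficit}
\int_{t_0}^{t_1}\big(M^2-\mean{f^2}_{r_0}\big)\mathrm dt\lesssim s^2M^2\ell^{-1/2}.
\end{equation}

On $\cE_s$, the ratio of logarithms in Lemma \ref{lem:bridge}(b) is bounded below. That lemma and \eqref{eq:deficit} give $\int_{\cE_s\cap[t_0,t_1]}\mean{f^2}_{r_0}\lesssim s^2M^2\ell^{-1/2}$. Adding \eqref{eq:deficit} once more, we get $|\cE_s\cap[t_0,t_1]|\lesssim s^2\ell^{-1/2}$.

Covering $[t,t/2]$ by intervals of length $s^2/4$, we conclude that $|\cE_s|\lesssim|t|\,|\log s|^{-1/2}$. The sets $\cE_s$ with $s=\rho^{5m\cdot2^i}$, $i\geq0$, cover the set in the statement. Summing over $i$ finishes the proof.
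\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We proved \eqref{eq:main.profile} in Section \ref{sec:prelim}. If the singularity has order at least $m$ for every $m$, then \eqref{eq:order} gives case (ii). Otherwise, the second alternative of Proposition \ref{prop:slow} holds for some $m=2k-1$. We keep the notation of Section \ref{sec:size} and prove (i).

Put $\Lambda=|t|\,|Q(t)|$. By \eqref{eq:slow2} and Lemma \ref{lem:motion}(b), $\lambda+|\xi|\lesssim\Lambda$. Work on $[t,t/2]$ with $z_1=0$ and the radii
\[
r_0=\tau\Lambda,\qquad r_1=\tau^{-1/12}\rho,\qquad\text{for which}\qquad\log\frac{r_1}{r_0}=\frac{m\tau}2+O(\log\tau).
\]
For $r_0\leq r=|z|\leq r_1$ we have $|q-\Pi|\lesssim|Q|$. By \eqref{eq:tail} and \eqref{eq:interior}, we also have $r|\beta|\lesssim(\Lambda/r)^2+\rho$. Use \eqref{eq:F} where $r\geq h$, and the bound $|F|\lesssim|\beta||q|+\rho^{m-1}$ where $r\leq h$. This gives $\int_{r_0}^{r_1}\mean{|F|}_r\,\mathrm dr\lesssim|Q|/\tau$. Moreover, $A_{w-P}(r,t')=a(t')+O(r_0\rho^{1/2}+r^2|Q|)$ by \eqref{eq:tail}. So Lemma \ref{lem:bridge}(a) for $y=w-P$, together with \eqref{eq:top1}, yields
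\begin{equation}\label{eq:final1}
\Big(\frac{m\tau}4+O(\log\tau)\Big)\big(a(t/2)-a(t)\big)=\int_t^{t/2}\big(Q-\mean q_{r_0}\big)\mathrm dt'+O(\tau^{-1/6}\Lambda).
\end{equation}

Next apply Lemma \ref{lem:bridge}(b) between the radii $r_0$ and $h(t/2)$. The logarithm of their ratio is comparable to $\tau$. With \eqref{eq:top2}, we get a constant $\delta_1>0$ such that
\begin{equation}\label{eq:final2}
\int_t^{t/2}\Big(1+\frac{\delta_1\tau}{\log(r_0/\lambda)}\Big)\mean{f^2}_{r_0}\,\mathrm dt'\leq(1+o(1))\int_t^{t/2}|Q|^2\,\mathrm dt' .
\end{equation}
Note also that $|\mean q_{r_0}|\leq(1+o(1))\mean{f^2}_{r_0}^{1/2}\leq(1+o(1))|Q(t')|$ at each time $t'$.

We use \eqref{eq:final2} twice. By Proposition \ref{prop:size}, $\log(r_0/\lambda)\lesssim\tau$ outside a set of measure $o(|t|)$. Hence $\int\mean{f^2}_{r_0}\leq(1-\delta_2)\int|Q|^2$ for some fixed $\delta_2>0$, and therefore $\int(|Q|-|\mean q_{r_0}|)\gtrsim\Lambda$. Let $\omega=c(t)/|c(t)|$. By \eqref{eq:slow1} and \eqref{eq:final1},
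\[
\operatorname{Re}\big(\bar\omega(a(t/2)-a(t))\big)\gtrsim\frac\Lambda\tau,\qquad|a(t/2)-a(t)|\lesssim\frac\Lambda\tau .
\]
Sum these over the times $2^{-i}t$. The quantity $\Lambda$ decays geometrically in $i$, while the argument of $c$ changes by only $O(i/\tau)$. Since $a\to0$, we deduce that $\lambda(t)\gtrsim\Lambda/\tau$ for \emph{all} $t$ near $0$.

Thus $\log(r_0/\lambda)\lesssim\log\tau$, and \eqref{eq:final2} now shows that $\int_t^{t/2}|\mean q_{r_0}|\,\mathrm dt'\lesssim\Lambda(\log\tau/\tau)^{1/2}$. This term is absorbed by the error in \eqref{eq:final1}. Summing \eqref{eq:final1} over the times $2^{-i}t$, and using $Q=c|t|^{k-1}$ and \eqref{eq:slow1}, we obtain
\begin{equation}\label{eq:final3}
a(t)=-\frac{4\,c(t)\,|t|^k}{km\tau}\big(1+O(\tau^{-1/6})\big).
\end{equation}

Substituting this in the first equation of \eqref{eq:slow1} gives
\[
\frac1c\frac{\mathrm dc}{\mathrm d\tau}=-\frac1{m\tau}+O(\tau^{-7/6}).
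\]
The error is integrable, so $c\,\tau^{1/m}$ converges to a nonzero complex number. As $1+1/m=2k/(2k-1)$, equation \eqref{eq:final3} becomes \eqref{eq:main.rate}. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
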